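\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\NC}{\mathsf{NC}}
\newcommand{\TC}{\mathsf{TC}}
\newcommand{\PT}{\mathsf{P}}
\newcommand{\LCE}{\textsc{LCE}}
\newcommand{\Basic}{\mathcal{B}}
\newcommand{\Tab}{\mathcal{T}}
\newcommand{\Diff}{\mathcal{D}}

\title{Lempel--Ziv Parsing of Compressed Strings in Parallel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent The LZ77 parse of a string is a fingerprint without collisions. It determines the string, it does not depend on how the string was given, and it has no more phrases than any grammar for the string has rules. We show that the LZ77 parse can be computed from a Straight Line Program (SLP) deterministically in $\NC^2$, although the string may be exponentially longer than the SLP. It follows that fully compressed pattern matching, longest common prefix and equality of SLP-compressed strings are all in $\NC^2$. To our knowledge, the only published polylogarithmic time algorithm for any of these problems is a randomized equality test based on fingerprints. We also compute longest common extensions in $\NC^2$ whenever the answer is at least an inverse polynomial fraction of the length of the string. Without a restriction on the answer, that problem is $\PT$-hard.
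\end{abstract}

\section{Introduction}
Let $G$ be a Straight Line Program (SLP) with $n$ rules that produces a string $S$ of length $N$. We consider the problem of computing the LZ77 parse~\cite{lz77} of $S$ from $G$ in parallel, using $n^{O(1)}$ processors and time polylogarithmic in $n$. Since $N$ can be exponential in $n$, we can afford neither to decompress $S$ nor to spend $\log N$ steps.

The problem arises from the use of fingerprints on compressed strings. Two grammars for the same string may look completely different, so algorithms compare short summaries that depend only on the string. The usual summary is the Karp--Rabin fingerprint~\cite{kr87}. Bille et al.~\cite{bille} showed how to obtain the fingerprint of any substring of $S$ in $O(\log N)$ time from $O(n)$ space, and used this to answer longest common extension queries. Fingerprints can collide, and the procedures in~\cite{bille} that rule out collisions take time at least $N$. The LZ77 parse is a summary that never collides, and it has at most $n$ phrases~\cite{rytter}. It also reveals more than equality. For example, the parse of $T\$P$ tells whether the pattern $P$ occurs in the text $T$.

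Sequentially, these problems are well understood. Equality of SLP-compressed strings is decidable in polynomial time~\cite{plandowski,hjm,msu}, and so is \emph{fully compressed pattern matching}, where both text and pattern are given by SLPs~\cite{krs,lifshits,jez}. Locally consistent parsing gives deterministic longest common extension queries~\cite{tomohiro} and the LZ77 parse~\cite{nishimoto}. See Lohrey~\cite{lohrey} for a survey. All these algorithms work through the rules of the grammar, or through about $\log N$ length scales, one after another.

Much less is known in parallel. The LZ77 parse of an \emph{uncompressed} string can be computed in $\NC$~\cite{cr91,naor}. G\k{a}sieniec, Gibbons and Rytter~\cite{ggr} showed that searching for an uncompressed pattern is in $\NC$ for grammar-like encodings of the text, but $\PT$-complete for general Lempel--Ziv encodings. K\"onig and Lohrey~\cite{kl} used polynomial fingerprints to place equality of SLPs in $\mathsf{coRNC}^2$, and left open whether it is in $\NC$. On the negative side, Lifshits and Lohrey~\cite{ll} proved that merely reading the character at a given position of an SLP-compressed string is $\PT$-complete. In spite of this, we prove the following.

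\begin{theorem}\label{thm:lz}
Given an SLP for a string $S$, the LZ77 parse of $S$, including the leftmost source of every phrase, can be computed deterministically in $\NC^2$.
\end{theorem}

\noindent Thus SLP-compressed strings have a canonical form that is computable in $\NC^2$, and hence in $O(\log^2 n)$ bits of working space~\cite{borodin}. By the results of~\cite{ggr}, the opposite conversion, from a Lempel--Ziv encoding to an SLP, is not in $\NC$ unless $\PT=\NC$.

Since random access is $\PT$-complete, we cannot follow an arbitrary position down the grammar. We only follow pairs of positions at which two substrings differ after a long agreement. We call such a pair a \emph{break}. Our main tool is a table that sends every break at one length scale to an equivalent break at a smaller scale, and whose size does not depend on how far apart the scales are. The table is small for the following reason. Any long substring contains a repeat, with a shift $\Delta$ that can be read off the grammar. Follow this repeat to the right in both of the substrings being compared. If it ends at corresponding places, then their relative offset is one of few values. Otherwise the break is the place where the repeat ends in one substring, and the other substring can be replaced by the first one shifted by $\Delta$. We compose two tables and use this observation to shrink the result. This doubles the number of scales that are skipped, so $O(\log n)$ doublings suffice.

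We build on several known ideas. Substrings are moved to the first occurrences of grammar rules as in Rytter's partial parse trees~\cite{rytter}, string attractors~\cite{kp} and block trees~\cite{blocktrees}. Discarding overlaps that are implied by periodicity goes back to Plandowski~\cite{plandowski}, and describing occurrences by arithmetic progressions to~\cite{krs,lifshits}. The tables, and the doubling that they allow, are the new ingredient.

Our model of computation is logspace-uniform Boolean circuits. All our bounds hold in the class $\TC^1\subseteq\NC^2$. The circuits have large polynomial size, which we have not tried to reduce.

\subsection{Pattern matching and longest common extensions}
Each of the following problems is solved by a single application of Theorem~\ref{thm:lz}.

\begin{corollary}\label{cor:pm}
Given SLPs for strings $T$ and $P$, we can do the following deterministically in $\NC^2$:
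\begin{enumerate}
\item[(i)] decide whether $P$ occurs in $T$, and find its leftmost occurrence;
\item[(ii)] compute the length of the longest common prefix of $T$ and $P$, and in particular decide whether $T=P$.
\end{enumerate}
\end{corollary}

\noindent So none of these problems is $\PT$-hard unless $\PT=\NC^2$. For positions $i$ and $j$ of $S$, the longest common extension $\LCE(i,j)$ is the length of the longest common prefix of the suffixes that start at $i$ and $j$.

\begin{theorem}\label{thm:lce}
Fix a constant $c$. Given an SLP of size $n$ for a string of length $N$, positions $i$ and $j$, and an integer $L\ge N/n^c$, we can decide deterministically in $\NC^2$ whether $\LCE(i,j)\ge L$, and if so compute $\LCE(i,j)$.
\end{theorem}

\noindent Some restriction on $L$ is necessary. After appending a character $\sigma$ to $S$, the test for $L=1$ decides whether a given position holds $\sigma$, which is the $\PT$-complete problem of~\cite{ll}.

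\section{Preliminaries}
All intervals are intervals of integers. The positions of $S$ form the interval $[0,N)$, and we put $S[x]=\#$ for all other integers $x$, where $\#$ is a new character. We write $S[I]$ for the substring on an interval $I$, and $I+d$ for $I$ shifted by $d$. The interval $I$ has \emph{period} $\Delta$ if $S[x]=S[x+\Delta]$ whenever $x,x+\Delta\in I$.

An SLP of size $n\ge2$ has $n$ nonterminals. Each has one rule, of the form $X\to\sigma$ or $X\to YZ$, and the rules are acyclic. Every node of the parse tree is labeled by a nonterminal and covers an interval of positions. The tree has depth less than $n$, so $N<2^n$.

For $0\le x<N$, let $e(x)$ be the largest $p\le N$ such that $S[x,p)$ also occurs at a position smaller than $x$. The two occurrences may overlap. We put $e(x)=x$ if $S[x]$ does not occur earlier. The \emph{LZ77 parse} cuts $S$ into phrases from left to right. If $e(x)>x$, the phrase starting at $x$ is $S[x,e(x))$, and it is stored as its length and its leftmost occurrence, called the \emph{source}. Otherwise the phrase is the character $S[x]$, stored explicitly.

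A \emph{round} is a computation by a logspace-uniform $\TC^0$ circuit. In a constant number of rounds we can sort, sum, or take the minimum of polynomially many integers of polynomially many bits, and we can multiply and divide them~\cite{hab}. Polynomially many independent computations can share their rounds. Our goal is to use $O(\log n)$ rounds in total. All integers below have $O(n\log n)$ bits, and every list has a polynomial size bound known in advance.

\subsection{Relocating substrings}
The length of the string produced by a nonterminal is a number of paths in the grammar, so repeated squaring of a matrix gives all lengths in $O(\log n)$ rounds. Repeated squaring over $(\min,+)$ then gives, for every nonterminal in the parse tree, the position of the leftmost node with that label. Call these nodes \emph{primary}. Let $\Gamma$ consist of $0$, $N$, and the first position of the right child of every primary internal node. Then $|\Gamma|\le n+1$.

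The parent of a primary node is primary. Hence the interval between two consecutive points of $\Gamma$ is the interval of a single node, which is either a leaf or not primary. We call these nodes \emph{blocks}, and we know their labels. An interval of $[0,N)$ that avoids $\Gamma$ lies in a block of length at least two, and such a block has an earlier copy. Therefore:
\begin{equation}\label{eq:left}
\text{the leftmost occurrence of any nonempty substring of $S[0,N)$ contains a point of $\Gamma$.}
\end{equation}
A position is \emph{$r$-close} if its distance to $\Gamma$ is at most $r$. A pair or an interval is $r$-close if all its positions are.

\begin{lemma}\label{lem:reloc}
Fix a constant $c$. In $O(\log n)$ rounds we can
\begin{enumerate}
\item[(i)] given an $n^c\lambda$-close interval $I$ of length $\lambda\ge2$, find $\delta$ such that $S[I+\delta]=S[I]$ and $I+\delta$ contains a point of $\Gamma$;
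\item[(ii)] find the characters at all $n^c$-close positions.
\end{enumerate}
\end{lemma}
\begin{proof}
If $I$ meets $\Gamma$, take $\delta=0$. If $I$ lies outside $[0,N)$, move it to start at $N$. Otherwise $I$ lies in a block and meets its first or its last $L=n^c\lambda+1$ positions. The two cases are symmetric, so assume the first.

For every nonterminal $Y$ we list the nodes in the parse tree of $Y$ that have length at least $\lambda$ and start at an offset less than $L$. Nodes of equal depth are disjoint, so there are at most $n(L/\lambda+1)$ of them. Given these lists up to depth $2^t$, we obtain them up to depth $2^{t+1}$ in $O(1)$ rounds: attach to each listed node the list of its label, add the offsets, and remove duplicates and nodes with offset at least $L$. After $O(\log n)$ rounds the lists are complete.

The list for the block of $I$ contains the lowest node whose interval contains $I$. Since $\lambda\ge2$, this node is internal, and $I$ contains the first position of its right child. Let $\delta$ move this node to the primary node with the same label. This proves (i). With $\lambda=1$ the lowest node is a leaf, which proves (ii).
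\end{proof}

\noindent We say that $\delta$ \emph{relocates} $I$. The statement of Lemma~\ref{lem:reloc} is invariant under the reflection $x\mapsto-x$. Sections~\ref{sec:basic}--\ref{sec:match} use the grammar only through this lemma and the bound $|\Gamma|\le n+1$. So each of their results also has a \emph{mirrored} version, with left and right exchanged.

\section{Basic shortcuts in SLPs}\label{sec:basic}
Let $\rho=256n$ and $h_k=\rho^k$. We call the integers $k=0,\dots,n$ \emph{levels}. A \emph{$k$-cell} is an interval $[z,z+h_k)$ where $z$ is a multiple of $h_k$. We write \emph{$k$-near} for $40h_k$-close. The $k$-near positions meet $O(n)$ $k$-cells, and their number is at most
\begin{equation}\label{eq:near}
(n+1)(80h_k+1)<h_{k+1}.
\end{equation}

Let $C_k(i)=S[i-4h_k,\,i+1)$ be the character at $i$ together with the $4h_k$ characters before it. A pair of positions $(i,j)$ is \emph{$k$-live} if $S[i-4h_k,i)=S[j-4h_k,j)$. It is a \emph{$k$-break} if in addition $S[i]\ne S[j]$. We write $(i,j)\equiv_k(i',j')$ if $C_k(i)=C_k(i')$ and $C_k(j)=C_k(j')$. This relation preserves being $k$-live and being a $k$-break. Each of these three notions at level $k$ implies the same notion at all lower levels.

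A \emph{move} is a map $\varphi(i,j)=(x+\delta,\,x'+\delta')$, where each of $x$ and $x'$ stands for one of the arguments $i$ and $j$, and $\delta,\delta'$ are constants. Both may stand for the same argument. Moves are closed under composition, and they do not increase distances in the maximum norm. Adding $t$ to both arguments adds $t$ to both coordinates of the image. A \emph{zone} is a set of pairs defined by restricting each of $i$, $j$ and $j-i$ to an interval, possibly empty or unbounded. Zones are closed under intersection and under preimages by moves. We write $Q(q,r)$ for the square of pairs within distance $r$ of the pair $q$ in the maximum norm.

A \emph{shortcut} $(Z,\varphi)$ consists of a zone and a move. It \emph{covers $q$ with margin $r$} if $Q(q,r)\subseteq Z$. For $b\ge a$, it is \emph{$(b,a)$-sound} if for every $q\in Z$
\begin{itemize}
\item $\varphi(q)$ is $a$-near, and
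\item if $q$ is $b$-live, then $\varphi(q)\equiv_a q$.
\end{itemize}
A $(b,a)$-sound shortcut is also $(b',a)$-sound for all $b'\ge b$. The \emph{composition} of $(Z,\varphi)$ and $(Z',\varphi')$ is $(Z\cap\varphi^{-1}(Z'),\,\varphi'\circ\varphi)$. If the first is $(b,m)$-sound and the second is $(m,a)$-sound, then the composition is $(b,a)$-sound. If the first covers $q$ and the second covers $\varphi(q)$, both with margin $r$, then the composition covers $q$ with margin $r$. We compose sets of shortcuts by forming all pairwise compositions.

\begin{lemma}\label{lem:basic}
Fix a constant $c\ge1$. For each level $k$ we can compute in $O(\log n)$ rounds a set $\Basic_k$ of $O(n^{2c+2})$ shortcuts that are $(k,k)$-sound and cover every $h_{k+c}$-close pair with margin $15h_k$.
\end{lemma}
\begin{proof}
Write $h=h_k$. There are $O(n^{c+1})$ cells $[z,z+h)$ that contain an $h_{k+c}$-close position. For each of them, let $\delta_z$ relocate $[z-20h,z+16h)$, and put $I_z=[z-15h,z+16h)$. For $i\in I_z$ we have $C_k(i+\delta_z)=C_k(i)$, and $i+\delta_z$ is $36h$-close. For each pair of cells, take the zone $I_z\times I_{z'}$ with the move $(i,j)\mapsto(i+\delta_z,j+\delta_{z'})$.
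\end{proof}

\noindent The same shifts find a repeat in every cell.

\begin{lemma}\label{lem:repeat}
Let $k\ge1$. Given the shifts $\delta_z$ for level $k-1$ and $c=3$, we can find in $O(1)$ rounds, in any $h_{k+2}$-close $k$-cell, positions $s<s'$ with $C_{k-1}(s)=C_{k-1}(s')$.
\end{lemma}
\begin{proof}
The cell consists of $\rho$ cells of level $k-1$, and each of them is shifted into the $(k-1)$-near positions. By~\eqref{eq:near}, two of the shifted cells intersect. Let $s$ and $s'$ be the two preimages of a common position.
\end{proof}

\section{Long shortcuts in SLPs}\label{sec:tables}
A \emph{$(b,a)$-table} is a set of $(b,a)$-sound shortcuts that covers every $b$-near $b$-break with margin $h_a$. This section proves that small tables exist and can be built quickly.

\begin{lemma}\label{lem:tables}
In $O(\log n)$ rounds we can compute, for all levels $b\ge a$, a $(b,a)$-table $\Tab_{b,a}$ with $O(n^{14})$ shortcuts.
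\end{lemma}

We first compute all sets $\Basic_k$ with $c=3$. If $b-a\le2$, then $\Basic_a$ is a $(b,a)$-table of size $O(n^8)$. For the rest of the section fix $b\ge a+3$, and write $h=h_a$. Let $m=\lfloor(a+b-1)/2\rfloor$, so that $a+1\le m\le b-2$. Let $\Psi$ be the composition of
\[
\Basic_{b-2},\qquad \Tab_{b-2,m},\qquad \Tab_{m,a+1},\qquad \Basic_a
\]
in this order. Its shortcuts are $(b-2,a)$-sound. A $50h_b$-close $(b-2)$-break is covered by $\Basic_{b-2}$ and sent to a $(b-2)$-near $(b-2)$-break. This is sent to an $m$-near $m$-break, and then to an $(a+1)$-near pair, which $\Basic_a$ covers. All four margins are at least $15h$. Hence
\begin{equation}\label{eq:psi}
\text{$\Psi$ covers every $50h_b$-close $(b-2)$-break with margin $15h$.}
\end{equation}

The set $\Psi$ is too large to use recursively. We will turn it into a $(b,a)$-table in $O(1)$ rounds, with a size bound that does not depend on $|\Psi|$. Both tables in $\Psi$ span fewer than $(b-a)/2$ levels. So all tables are obtained in $O(\log n)$ stages, where stage $t$ builds those with $b-a\le2^t$.

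\subsection{Breaks in a band}
We first deal with breaks whose offset $j-i$ is approximately known.

\begin{lemma}\label{lem:band}
Given $\Psi$ and an integer $d_0$, we can compute in $O(1)$ rounds a set $U(d_0)$ of $O(n^4)$ multiples of $h$, and a move $\varphi_t$ for each $t\in U(d_0)$, with the following properties. Here $Q_t=Q((t,t+d_0),8h)$.
\begin{enumerate}
\item[(i)] Each shortcut $(Q_t,\varphi_t)$ is $(b-2,a)$-sound.
\item[(ii)] If $(i,j)$ is a $50h_b$-close $(b-1)$-break and $|j-i-d_0|\le4h$, then $i\in[t,t+h)$ for some $t\in U(d_0)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call a $51h_b$-close multiple $t$ of $h$ \emph{available} if $Q_t\subseteq Z$ for some $(Z,\varphi)\in\Psi$. Let $\varphi_t$ be the move of the first such shortcut. This gives (i). The pair
\[
(x_t,x'_t)=\varphi_t(t,t+d_0)
\]
is $a$-near, and for a fixed move, $x_t-t$ is constant. So each shortcut of $\Psi$ leaves only $O(n)$ values of $t$ to try, and we can list all available $t$.

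The \emph{key} of an available $t$ consists of the $(b-1)$-cell containing $t$, the $a$-cells containing $x_t$ and $x_t'$, and the choice of argument that $\varphi_t$ makes in each coordinate. There are $O(n\rho\cdot n^2)=O(n^4)$ keys. For each key, let $t_1$ be the smallest $t$ with that key. Let $t_2$ be the smallest $t$ with that key for which $x'_t-x_t\ne x'_{t_1}-x_{t_1}$, if there is one. We put into $U(d_0)$ the values $t$ with that key that lie in $[t_1,t_1+4h]$ or in $[t_2,t_2+4h]$. These are at most ten values per key.

Let $(i,j)$ be as in (ii), let $d=j-i$, and let $t=h\lfloor i/h\rfloor$. We have $(i,j)\in Q_t\subseteq Q((i,j),13h)$, so $t$ is available by~\eqref{eq:psi}. By soundness,
\[
(X,X+D)=\varphi_t(i,j)
\]
is an $a$-break. Suppose that $t\notin U(d_0)$, and let $t_1$ and $t_2$ belong to the key of $t$.

Consider $r\in\{1,2\}$ such that $t_r$ exists and $t_r\le t$. Then $t_r\le t-5h$, because $t$ was not selected. Put $(X_r,X_r+D_r)=\varphi_{t_r}(t_r,t_r+d)$. For $|y|\le4h$, the pair $(t_r+y,\,t_r+y+d)$ lies in $Q_{t_r}$, and
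\[
i-h_{b-1}-5h\le t_r+y<i .
\]
Since $(i,j)$ is $(b-1)$-live, this pair is $(b-2)$-live and its two characters are equal. By soundness, $S[X_r+y]=S[X_r+D_r+y]$. The moves $\varphi_t$ and $\varphi_{t_r}$ choose the same arguments, so the contributions of $d-d_0$ cancel in the differences
\[
X-X_r=(x_t-x_{t_r})+(i-t),\qquad D-D_r=(x'_t-x_t)-(x'_{t_r}-x_{t_r}).
\]
As the keys agree, both differences are less than $2h$ in absolute value. Hence
\begin{equation}\label{eq:shift}
S[x]=S[x+D_r]\qquad\text{whenever }|x-X|\le2h .
\end{equation}

This applies to $r=1$. If $D=D_1$, it contradicts $S[X]\ne S[X+D]$. So $D\ne D_1$. Then $t_2$ exists and $t_2\le t$, so~\eqref{eq:shift} also holds for $r=2$. Let $D^-<D^+$ be the two values $D_1\ne D_2$, and let $\pi=D^+-D^-$, so that $0<\pi<2h$. Using~\eqref{eq:shift} at $X$, at $X-\pi$, and at $x=X+D-D^+$, we get
\begin{align*}
S[X]&=S[X+D^-]=S[X-\pi+D^+]=S[X-\pi],\\
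S[X+D]&=S[x+D^+]=S[x+D^-]=S[X+D-\pi].
\end{align*}
The right-hand sides are equal because $(X,X+D)$ is $a$-live. So $S[X]=S[X+D]$, a contradiction.
\end{proof}

\subsection{Building the table}
There are $O(n^2)$ pairs $(P,P')$ of $b$-cells that both contain a $b$-near position. We cover the $b$-near $b$-breaks in $P\times P'$ separately for each pair. Let $\Omega$ be $P\times P'$ with both intervals widened by $h$ at both ends. Write $P=[z,z+h_b)$, and apply Lemma~\ref{lem:repeat} to the cell $[z-2h_b,z-h_b)$. This gives $s<s'$ with $C_{b-1}(s)=C_{b-1}(s')$. Put
\[
\Delta=s'-s,\qquad U=U(-\Delta),\qquad \Diff=\{t'-t : t,t'\in U\}.
\]
Call a position $x$ a \emph{stop} if $(x,x-\Delta)$ is a $50h_b$-close $(b-1)$-break. By Lemma~\ref{lem:band}, every stop lies in $[t,t+h)$ for some $t\in U$. So the difference of any two stops is at distance less than $h$ from $\Diff$.

\begin{lemma}\label{lem:dichotomy}
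Let $(i,j)\in\Omega$ be $b$-live, and let $j-i$ be at distance at least $h$ from $\Diff$. Then $(i,i-\Delta)$ and $(j,j-\Delta)$ are $46h_b$-close and $(b-1)$-live, and $C_a(i-\Delta)=C_a(j-\Delta)$.
\end{lemma}
\begin{proof}
Let $d=j-i$. We have $S[x]=S[x+d]$ for all $x\in[i-4h_b,i)$. All positions in $[i-4h_b,i]$ and $[j-4h_b,j]$ are $46h_b$-close. The choice of the cell gives $i-4h_b\le s-4h_{b-1}$ and $s'<i$.

We show by induction on $x=s',\dots,i$ that $(x,x-\Delta)$ is $(b-1)$-live. This holds for $x=s'$. Whenever it holds for $x$, the pair $(x+d,x+d-\Delta)$ is $(b-1)$-live too, since the positions involved lie in the matching intervals. If $x<i$ and $S[x]\ne S[x-\Delta]$, then $x$ and $x+d$ are both stops, which the assumption on $d$ excludes. So $S[x]=S[x-\Delta]$, and the induction continues. The case $x=i$ gives the first claim. The second holds because $[i-\Delta-4h,\,i-\Delta]\subseteq[i-4h_b,i)$.
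\end{proof}

\noindent We add three kinds of shortcuts to the table. In the last two, $\varphi_t$ is the move that Lemma~\ref{lem:band} gives for $d_0=-\Delta$, and $E$ ranges over the maximal intervals of integers at distance at least $2h$ from $\Diff$.
\begin{description}
\item[Type 1] For each $d_0\in\Diff$, the shortcuts that Lemma~\ref{lem:band} gives for $d_0$.
\item[Type 2] For each $t\in U$ and each $E$, the zone $\{(i,j)\in\Omega : i\in[t-h,t+2h),\ j-i\in E\}$ with the move $(i,j)\mapsto\varphi_t(i,i-\Delta)$.
\item[Type 3] For each $t\in U$ and each $E$, the zone $\{(i,j)\in\Omega : j\in[t-h,t+2h),\ j-i\in E\}$ with the move that computes $\varphi_t(j,j-\Delta)$ and exchanges its two coordinates.
\end{description}

\paragraph{Soundness.} Type~1 is sound by Lemma~\ref{lem:band}. Let $(i,j)$ lie in a zone of type~2. Then $(i,i-\Delta)\in Q_t$, so the image is $a$-near. Suppose that $(i,j)$ is $b$-live. If $j$ were a stop, it would lie in $[t',t'+h)$ for some $t'\in U$, and then $|j-i-(t'-t)|<2h$, contrary to $j-i\in E$. So $j$ is not a stop, and Lemma~\ref{lem:dichotomy} gives
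\[
C_a(j)=C_a(j-\Delta)=C_a(i-\Delta).
\]
By the same lemma $(i,i-\Delta)$ is $(b-1)$-live. Therefore $(i,j)\equiv_a(i,i-\Delta)\equiv_a\varphi_t(i,i-\Delta)$. For type~3 the same argument shows that $i$ is not a stop and that $(i,j)\equiv_a(j-\Delta,j)$.

\paragraph{Covering.} Let $(i,j)\in P\times P'$ be a $b$-near $b$-break. If $|j-i-d_0|\le4h$ for some $d_0\in\Diff$, then by Lemma~\ref{lem:band} a shortcut of type~1 covers it with margin $h$. Otherwise Lemma~\ref{lem:dichotomy} applies. Since $S[i-\Delta]=S[j-\Delta]$ and $S[i]\ne S[j]$, one of $i$ and $j$ is a stop, and so lies in $[t,t+h)$ for some $t\in U$. The square $Q((i,j),h)$ lies in $\Omega$. Its offsets are within $2h$ of $j-i$, so they all lie in one interval $E$. Hence the square is contained in a zone of type~2 or~3.

\medskip
Finally, $|U|=O(n^4)$ and $|\Diff|=O(n^8)$, and there are at most $|\Diff|+1$ intervals $E$. So each pair of cells contributes $O(n^{12})$ shortcuts, and the table has $O(n^{14})$, whatever the size of $\Psi$. The construction takes $O(1)$ rounds. This proves Lemma~\ref{lem:tables}.

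\section{Matches in SLPs}\label{sec:match}
A \emph{match} $(A,d)$ consists of a nonempty interval $A$ and an offset $d\ne0$ such that $A$ and $A+d$ lie in $[0,N)$ and $S[A]=S[A+d]$. Its \emph{extension} is the match $(A',d)$ with $A'\supseteq A$ as large as possible. If an interval $A\subseteq[0,N)$ of length greater than $\Delta$ has period $\Delta$, then its \emph{$\Delta$-run} is the largest interval that contains $A$ and has period $\Delta$. Computing a $\Delta$-run amounts to extending a match with offset $\Delta$.

\subsection{Extending a match}
\begin{lemma}\label{lem:scan}
Fix a constant $c$. Given a level $k$ and an offset $d$, we can compute in $O(\log n)$ rounds polynomially many triples $(i,\sigma,\sigma')$ such that
\begin{enumerate}
\item[(i)] for every triple, if $(i,i+d)$ is $k$-live, then $\sigma=S[i]$ and $\sigma'=S[i+d]$;
\item[(ii)] if $(i,i+d)$ is an $h_{k+c}$-close $k$-break, then $i$ appears in a triple.
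\end{enumerate}
\end{lemma}
\begin{proof}
Compose $\Basic_k$, built for the constant $c$, with $\Tab_{k,0}$. The result is $(k,0)$-sound and covers every $h_{k+c}$-close $k$-break. For each of its shortcuts $(Z,\varphi)$ and each of the $O(n)$ $0$-near positions $x$, there is exactly one $i$ for which the first coordinate of $\varphi(i,i+d)$ is $x$. If $(i,i+d)\in Z$, report $i$ with the two characters at $\varphi(i,i+d)$. These are known by Lemma~\ref{lem:reloc}(ii).
\end{proof}

\begin{lemma}\label{lem:extend}
Fix a constant $c\ge1$. Given a match $(A,d)$ with $|A|\ge4$ such that $A$ and $A+d$ are $n^c|A|$-close, we can compute its extension in $O(\log n)$ rounds.
\end{lemma}
\begin{proof}
We find the right end; the left end is found by the mirrored procedure. Let $i$ be the first position of $A$, and let $p$ be the first position after $i$ with $S[p]\ne S[p+d]$. It exists and is at most $N$, because $d\ne0$. Let $k$ be the largest level with $4h_k\le p-i$. Since $|A|\le p-i<4h_{k+1}$, the pair $(p,p+d)$ is an $h_{k+c+2}$-close $k$-break.

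Apply Lemma~\ref{lem:scan} with the constant $c+2$ at all levels $k'$ in parallel. Keep a triple $(x,\sigma,\sigma')$ of level $k'$ if $x\ge i+4h_{k'}$ and $\sigma\ne\sigma'$. A triple with $x=p$ is kept at level $k$. If $i+4h_{k'}\le x<p$, then $(x,x+d)$ is $k'$-live with equal characters, so the triple is not kept. Hence $p$ is the smallest position kept.
\end{proof}

\noindent The algorithm of Lemma~\ref{lem:extend} does not check that its input is a match. On other inputs it still stops after $O(\log n)$ rounds, but its output is meaningless. We next show how to obtain matches that are known to be true.

\subsection{Verifying occurrences}
Fix $g\in\Gamma$. For the levels $k$ with $4h_k\le g$, let $W_k=S[g-4h_k,g)$. The \emph{window} of a position $j$ at level $k$ is $[j-4h_k,j)$. Call $j$ a \emph{$k$-occurrence} if $j$ is $h_{k+2}$-close and its window spells $W_k$.

\begin{lemma}\label{lem:occ}
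For each level $k$ with $4h_k\le g$, we can compute one of the following in $O(\log n)$ rounds.
\begin{enumerate}
\item[(A)] The list of all $k$-occurrences, which has polynomial size.
\item[(B)] A period $\Delta<h_{k-1}$ of $W_k$, the $\Delta$-run $R_g$ of the window of $g$, and polynomially many pairs $(R,r)$, where $R$ is a $\Delta$-run and $r$ is an integer. Each pair satisfies
\[
S[x]=S[y]\qquad\text{whenever }x\in R,\ y\in R_g\text{ and }x-r\equiv y-g\pmod\Delta .
\]
An $h_{k+2}$-close position $j$ is a $k$-occurrence if and only if, for some listed pair, the window of $j$ lies in $R$ and $j\equiv r\pmod\Delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
We treat all levels together. The proof has four steps.

\emph{Classifying the levels.} For $k\ge2$, apply Lemma~\ref{lem:repeat} to a $(k-1)$-cell inside $[g-2h_{k-1},g)$. This gives a match of length more than $4h_{k-2}$ inside the window of $g$, with an offset $0<\Delta_k<h_{k-1}$. Extend this match. Call level $k$ \emph{periodic} if $W_k$ has period $\Delta_k$, which the extension reveals, and \emph{aperiodic} otherwise. Levels $0$ and $1$ count as aperiodic.

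For each aperiodic level we compute a polynomial set of $h_{k+2}$-close \emph{candidates} that contains all $k$-occurrences. For $k\le1$ take all $h_{k+2}$-close positions. For $k\ge2$, the extension ends on one side at a mismatch $(u,u+\Delta_k)$ inside the window of $g$. This is a $(k-2)$-break or a mirrored $(k-2)$-break, and the characters that witness this all lie in the window. So for every $k$-occurrence $j$, the pair $(u+j-g,\,u+j-g+\Delta_k)$ is a break of the same kind, and it is $2h_{k+2}$-close. Lemma~\ref{lem:scan}, or its mirrored version, lists polynomially many possibilities for $u+j-g$, and hence for $j$.

\emph{Skipping periodic levels.} Let $k$ be periodic, let $a\ge1$ be the largest aperiodic level below $k$, and put $\Delta=\Delta_{a+1}<h_a$. Then $W_k$ has period $\Delta$. Indeed, suppose that $W_l$ has period $\Delta$, where $a<l<k$. Two positions of $W_{l+1}$ at distance $\Delta$ can be shifted by a multiple of its period $\Delta_{l+1}$ into its suffix $W_l$, because $\Delta+\Delta_{l+1}\le4h_l$. So $W_{l+1}$ has period $\Delta$ as well.

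For each $2h_{k+2}$-close $k$-cell $I$, let $\delta$ relocate $I$. Choose an interval of length $5h_a$ inside $I+\delta$ that contains a point of $\Gamma$, and let $J$ consist of its last $\Delta$ positions. Every $j'\in J$ is $5h_a$-close, and its window at level $a$ lies in $I+\delta$. For an $a$-occurrence $j'\in J$ we define $R(I,j')$ as follows. Compute the $\Delta$-run of the window of $j'$. If this run contains $I+\delta$, then $I$ has period $\Delta$, and we let $R(I,j')$ be the $\Delta$-run of $I$. Otherwise $R(I,j')$ is empty. Lemma~\ref{lem:extend} applies to both runs, since each starts from a match whose length is at least an inverse polynomial fraction of its distance to $\Gamma$.

Let $j$ be an $h_{k+2}$-close position whose window at level $k$ contains $I$, and let $j'\in J$ satisfy $j'-\delta\equiv j\pmod\Delta$. We claim that
\begin{equation}\label{eq:skip}
\text{$j$ is a $k$-occurrence}\iff\text{$j'$ is an $a$-occurrence and $[j-4h_k,j)\subseteq R(I,j')$.}
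\end{equation}
If $j$ is a $k$-occurrence, then its window has period $\Delta$ and ends with $W_a$. So $W_a$ also ends just before $j'-\delta$, and hence just before $j'$. Moreover, $I$ and $I+\delta$ have period $\Delta$, so $R(I,j')$ contains the window of $j$. Conversely, assume the right-hand side. The run $R(I,j')$ contains the window of $j$ and a copy of $W_a$ ending just before $j'-\delta$. So the window has period $\Delta$ and has the same last $\Delta$ characters as $W_k$. It therefore spells $W_k$.

\emph{Verifying the candidates.} To every level $k\ge2$ and $h_{k+2}$-close position $j$ we assign a \emph{successor} $(k',j')$, where $k'<k$ and $j'$ is $h_{k'+2}$-close, and a \emph{bit}. They will satisfy: $j$ is a $k$-occurrence if and only if $j'$ is a $k'$-occurrence and the bit is $1$.
\begin{itemize}
\item If $k$ is periodic, choose a $k$-cell $I$ in the window of $j$. The successor is the pair $(a,j')$ of~\eqref{eq:skip}. We run the computation of $R(I,j')$, and the bit says whether the result contains the window of $j$.
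\item If $k$ is aperiodic, let $\delta$ relocate $[j-4h_{k-1},j)$. The successor is $(k-1,j+\delta)$. If $j=g$, the bit is $1$. Otherwise we run the algorithm of Lemma~\ref{lem:extend} on $([j-4h_{k-1},j),\,g-j)$, and the bit says whether the result contains $[j-4h_k,j)$.
\end{itemize}
In both cases the bit is computed correctly if the successor is an occurrence, and its value is irrelevant otherwise. So successors and bits can be computed for all levels at once, before we know any occurrences.

Form a graph whose nodes are the candidates $(k,j)$ of all aperiodic levels, together with those of their successors that lie on periodic levels. The successor of a node on a periodic level lies on an aperiodic level. Mark a node of level $k\ge2$ as \emph{false} if its bit is $0$, or if its successor lies on an aperiodic level and is not a candidate. Mark a node of level $k\le1$ as false if it is not an occurrence, which we check using Lemma~\ref{lem:reloc}(ii). By induction on the level, a node is an occurrence exactly when the path of successors starting at it contains no false node. The graph has polynomial size, so pointer jumping decides this for all nodes in $O(\log n)$ rounds.

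\emph{The output.} For an aperiodic level we now have (A). For a periodic level we list the pairs $(R(I,j'),\,j'-\delta)$ over all cells $I$ as above and all $a$-occurrences $j'\in J$ for which $R(I,j')$ is not empty. The $\Delta$ characters before $j'-\delta$ lie in $R(I,j')$ and equal those before $g$. This gives the displayed property in (B), and with it the ``if'' direction. The ``only if'' direction follows from~\eqref{eq:skip}.
\end{proof}

\section{LZ77 parsing of compressed strings}
We now prove Theorem~\ref{thm:lz}. We first compute a small family of true equalities between substrings that explains every phrase, and then read the parse off this family.

\subsection{Certificates for the phrases}
A \emph{twin} $(R,R',\Delta,d_0)$ consists of two $\Delta$-runs and an integer such that $S[x]=S[y]$ whenever $x\in R$, $y\in R'$ and $y-x\equiv d_0\pmod\Delta$. Let $F$ be an interval and $d$ an offset. A match $(A,d)$ \emph{certifies} $(F,d)$ if $F\subseteq A$. A twin certifies $(F,d)$ if $F\subseteq R$, $F+d\subseteq R'$ and $d\equiv d_0\pmod\Delta$. In both cases $S[F]=S[F+d]$.

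\begin{lemma}\label{lem:family}
In $O(\log n)$ rounds we can compute a polynomial family of matches and twins with the following property. Let $e(x)>x$, let $F=[x,e(x))$, and let $F+d$ be the leftmost occurrence of $S[F]$. Then some member of the family certifies $(F,d)$.
\end{lemma}
\begin{proof}
The family contains all matches $(A,d)$ with $|A|\le8$ for which $A$ and $A+d$ are $8$-close. These are found using Lemma~\ref{lem:reloc}(ii). Next we apply Lemma~\ref{lem:occ} to every $g\in\Gamma$ and every level $k$ with $4h_k\le g$. For a $k$-occurrence $j\ne g$, let $M(j)$ be the extension of the match $([j-4h_k,j),\,g-j)$, computed by Lemma~\ref{lem:extend}.
\begin{itemize}
\item In case (A) we add $M(j)$ for all $k$-occurrences $j\ne g$.
\item In case (B), for each listed pair $(R,r)$ we add the twin $(R,R_g,\Delta,g-r)$. Write $R=[\alpha,\beta)$ and $R_g=[\alpha',\beta')$. We also add $M(j)$ for $j=g-(\alpha'-\alpha)$ and for $j=g-(\beta'-\beta)$, provided that $j$ is a $k$-occurrence other than $g$.
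\end{itemize}
Finally we do the same with the mirrored version of Lemma~\ref{lem:occ}.

Let $F$ and $d$ be as in the statement, and let $\ell=|F|$. Either $e(x)=N$, or the substring on $[x,e(x)]$ has no earlier occurrence. By~\eqref{eq:left}, in both cases $[x,e(x)]$ contains a point of $\Gamma$, so $F$ is $\ell$-close. Again by~\eqref{eq:left}, $F+d$ contains a point $g\in\Gamma$. If $\ell\le8$, then $(F,d)$ is itself in the family.

Let $\ell\ge9$. At least $(\ell-1)/2$ positions of $F+d$ lie on one side of $g$. Assume that this is the left side; the other case is mirrored. Let $k$ be the largest level with $4h_k\le(\ell-1)/2$. Then $\ell\le8h_{k+1}\le h_{k+2}$, so $j=g-d$ is a $k$-occurrence, and its window lies in $F$. The match $M(j)$ certifies $(F,d)$, so in case (A) we are done.

In case (B), take a listed pair $(R,r)$ such that $R$ contains the window of $j$ and $j\equiv r\pmod\Delta$. The largest subinterval of $F$ that contains this window and has period $\Delta$ is $R\cap F$. The corresponding subinterval of $F+d$ is $R_g\cap(F+d)$. Since $S[F]=S[F+d]$, we get
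\[
(R\cap F)+d=R_g\cap(F+d).
\]
If $F\subseteq R$, the twin certifies $(F,d)$. Otherwise one end of $R$ lies strictly inside $F$, and shifting it by $d$ gives the same end of $R_g$. Then $d=\alpha'-\alpha$ or $d=\beta'-\beta$, so $M(j)$ was added.
\end{proof}

\subsection{Finding the phrase boundaries}
The greedy parse is defined sequentially, but its boundaries belong to a small set that we can write down in advance. Let $V$ consist of those of the following positions that lie in $[0,N]$:
\begin{itemize}
\item $g$ and $g+1$ for every $g\in\Gamma$;
\item $\beta$ for every match $([\alpha,\beta),d)$ in the family;
\item for every twin $([\alpha,\beta),[\alpha',\beta'),\Delta,d_0)$ in the family, $\beta$ and the at most two positions $\beta'-d$ with $d\equiv d_0\pmod\Delta$ and $|d-(\alpha'-\alpha)|<\Delta$.
\end{itemize}

\begin{lemma}\label{lem:ends}
For every $x\in[0,N)$ we have $\max(e(x),x+1)\in V$.
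\end{lemma}
\begin{proof}
If $e(x)=x$, then $x\in\Gamma$ by~\eqref{eq:left}, so $x+1\in V$. Otherwise let $F$ and $d<0$ be as in Lemma~\ref{lem:family}. If a match $([\alpha,\beta),d)$ certifies $(F,d)$, then $e(x)\le\beta$ and $S[x,\beta)$ occurs earlier, so $e(x)=\beta$.

Suppose that a twin certifies $(F,d)$, and let $p=\min(\beta,\beta'-d)$. Then $e(x)\le p$, and the twin also certifies $([x,p),d)$, so $e(x)=p$. If $p=\beta$ we are done, so let $p=\beta'-d<\beta$. We have $x<\alpha+\Delta$, since otherwise $S[x,\beta)$ would occur at $x-\Delta$. We also have $x+d<\alpha'+\Delta$, since otherwise $S[F]$ would occur at $x+d-\Delta$, to the left of its leftmost occurrence. Together with $x\ge\alpha$ and $x+d\ge\alpha'$, this gives $|d-(\alpha'-\alpha)|<\Delta$. Hence $p\in V$.
\end{proof}

\noindent For all $x<p$ in $V$ in parallel, we compute the smallest offset $d$ such that $([x,p),d)$ is certified by the family, if there is one. This takes $O(1)$ rounds, with one division for each twin. For each $x\in V\setminus\{N\}$, choose the largest $p$ for which this offset is negative.

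Every certified equality is true. So by Lemmas~\ref{lem:family} and~\ref{lem:ends}, if $e(x)>x$, then $p=e(x)$, and $x+d$ is the leftmost occurrence of $S[x,p)$. In this case we draw an edge from $x$ to $p$. If there is no such $p$, then $e(x)=x$ and $x\in\Gamma$. We then draw an edge from $x$ to $x+1$ and read $S[x]$ using Lemma~\ref{lem:reloc}(ii).

The phrases of the LZ77 parse are the edges on the path from $0$ to $N$. We find this path by pointer jumping and output its edges in sorted order. The whole algorithm has a constant number of phases, each of $O(\log n)$ rounds. It therefore runs in $\TC^1\subseteq\NC^2$, and Theorem~\ref{thm:lz} is proved.

\section{Pattern matching and longest common extensions}
\begin{proof}[Proof of Corollary~\ref{cor:pm}]
Let $\$$ be a new character. For (i), parse $T\$P$. The character $\$$ forms a phrase by itself, so a phrase starts at the first position of $P$. An earlier occurrence of $P$ cannot contain $\$$, so it must lie in $T$. Hence $P$ occurs in $T$ if and only if this phrase has a source and has length $|P|$. The source is then the leftmost occurrence.

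For (ii), parse $\$T\$P$. No character precedes the first $\$$, so a phrase that starts inside $T$ cannot contain the second $\$$. Thus a phrase starts at the second $\$$, and its source is position $0$. Its length is one more than the length of the longest common prefix of $T$ and $P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lce}]
We may assume that $i\ne j$ and $i+L,j+L\le N$, since the other cases are trivial. Every position of $S$ is $n^cL$-close. If $L\le8$, then Lemma~\ref{lem:reloc}(ii) decompresses $S$, and we compare directly.

Otherwise let $\delta$ relocate $[i,i+L)$, and let $g\in\Gamma$ lie in the shifted interval. Up to mirroring, at least $(L-1)/2$ of its positions lie to the left of $g$. Let $k$ be the largest level with $4h_k\le(L-1)/2$, and put $i_0=g-\delta$ and $j_0=i_0+j-i$. The window of $i_0$ lies in $[i,i+L)$ and spells $W_k$. Relocate the window of $j_0$, and use Lemma~\ref{lem:occ} to decide whether it spells $W_k$. If it does not, then $\LCE(i,j)<L$. If it does, then $([i_0-4h_k,i_0),\,j-i)$ is a match. Its length is $\Omega(L/n)$, so Lemma~\ref{lem:extend} gives its extension $([\alpha,\beta),\,j-i)$. Now $\LCE(i,j)\ge L$ if and only if $[i,i+L)\subseteq[\alpha,\beta)$, and in that case $\LCE(i,j)=\beta-i$.
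\end{proof}

\end{document}
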